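\documentclass[a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\db}{\bar\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\title{A spectral Lefschetz theorem for random complex submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

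\begin{abstract}
In a complex projective manifold $X$ of dimension $n$, we consider the zero set $Z$ of a random holomorphic section of $\cE\otimes\cL^d$, where $\cL$ is a positive line bundle and $\cE$ is a vector bundle. We assume that $Z$ has dimension $m\geq 2$. We find the limit, as $d$ goes to infinity, of every non-zero eigenvalue of the Hodge Laplacian of $Z$, on forms of every degree. The eigenvalues on primitive coclosed forms of degree $k<m$ converge to those of $X$ multiplied by $\frac{m-k}{n-k}$, and they determine all the others. In particular, the Hodge Laplacian has a spectral gap independent of $d$, even in the middle degree, where the dimension of its kernel grows like $d^n$. The proof combines the Kac--Rice formula, the Hodge--Riemann relations and a local Lefschetz theorem with $L^2$ estimates.
\end{abstract}

\section{Introduction}

By the Lefschetz hyperplane theorem, a smooth ample divisor has the same cohomology as the ambient manifold below its middle degree. In terms of Hodge theory, this describes the kernel of the Laplacian on the differential forms of the divisor. Does the ambient manifold also determine the non-zero eigenvalues? And is the kernel separated from them by a gap that survives as the degree of the divisor grows? One cannot expect this of every divisor, since a divisor may be close to a very singular one. It is therefore natural to choose it at random.

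The zero sets of random holomorphic sections were studied as currents by Shiffman and Zelditch \cite{SZ}, and by Bleher, Shiffman and Zelditch \cite{BSZ}. Their Riemannian geometry was taken up by Ancona and Gayet \cite{AG1}, who ask for the laws of their metric invariants and for better bounds on their spectral gap. In this paper we solve this problem for the low eigenvalues of the Laplacian on differential forms.

We first fix the framework. Let $X$ be a connected complex projective manifold of dimension $n$. Let $\cL$ be a holomorphic Hermitian line bundle whose curvature $\omega$ is a K\"ahler form, and let $g$ be the associated metric. Let $\cE$ be a holomorphic Hermitian vector bundle of rank $r\geq1$. We set $m=n-r$ and assume that $m\geq2$, because the Hodge spectrum of a curve reduces to its spectrum on functions. Let $s$ be a standard complex Gaussian vector in $H^0(X,\cE\otimes\cL^d)$ for the $L^2$ product. For $d$ large, its zero set $Z=Z_s$ is almost surely a complex submanifold of dimension $m$. We give it the metric induced by $g$.

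Let $M$ be a compact K\"ahler manifold of dimension $N$. We denote by $\Delta=\dd\dd^*+\dd^*\dd$ its Hodge Laplacian and by $\Lambda$ the adjoint of $L=\omega\wedge\cdot\,$. For $p+q<N$, we set
\[
P^{p,q}(M)=\{\alpha\in\Omega^{p,q}(M)\mid \Lambda\alpha=0,\ \dd^*\alpha=0\}.
\]
This space of primitive coclosed forms is stable under $\Delta$. Let $\lambda^{p,q}_1(M)\leq\lambda_2^{p,q}(M)\leq\cdots$ be the eigenvalues of $\Delta$ on it, counted with multiplicity, and let $\lambda_+^{p,q}(M)$ be the first positive one. These sequences determine the whole positive spectrum of $\Delta$, with multiplicities and in every bidegree (see Lemma~\ref{structure}).

\begin{thm}\label{main}
There exist $c>0$, depending only on $n$, and events $\mathcal{G}_d$ of probability $1-O(d^{-5/4})$ with the following property. For all $p,q$ such that $p+q<m$ and for all $j\geq1$, uniformly on $\mathcal G_d$ as $d$ goes to infinity:
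\[
\lambda_j^{p,q}(Z_s)=\frac{m-p-q}{n-p-q}\,\lambda_j^{p,q}(X)+O(d^{-c}).
\]
\end{thm}

By the Borel--Cantelli lemma, the convergence is almost sure for any coupling of the different values of $d$. The factor $\frac{m-k}{n-k}$ decreases with the degree $k$, and it would vanish for $k=m$, which is where the Lefschetz theorem stops. In that degree the Betti number of $Z$ has order $d^n$. These many harmonic forms are nevertheless accompanied by no small positive eigenvalue.

\begin{thm}\label{gap}
Let $0\leq k\leq m$. Uniformly on $\mathcal G_d$, the smallest positive eigenvalue of $\Delta$ on the $k$-forms of $Z_s$, which is also the one on $(2m-k)$-forms, equals
\[
\min_{p+q\leq\min(k,m-1)}\ \frac{m-p-q}{n-p-q}\,\lambda_+^{p,q}(X)+O(d^{-c}).
\]
In particular, there exists $C$ such that, for $d$ large and on $\mathcal G_d$, every exact form $\eta$ on $Z_s$, of any degree, can be written $\eta=\dd\beta$ with $\Norm{\beta}_{L^2}\leq C\Norm{\eta}_{L^2}$.
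\end{thm}

The earlier spectral estimates we know of concern functions. Bourguignon, Li and Yau \cite{BLY} bounded from above the first eigenvalue of a submanifold of projective space. In our setting, Ancona and Gayet \cite{AG1} proved that the first eigenvalue is at least $\exp(-d^{C})$ with high probability. For curves, they later replaced this by a negative power of $d$, see \cite{AG2}. We know of no estimate for forms of positive degree on random submanifolds, and these forms are the subject of this paper. Functions are treated along with them because the proof needs all degrees at once. On the topological side, Gayet \cite{Gay} showed that the expected Betti numbers of $Z$ in a fixed open set are $o(d^n)$ outside the middle degree.

Forms of positive degree raise two specific difficulties. First, the restriction to $Z$ of an element of $P^{p,q}(X)$ is in general neither primitive nor coclosed, so it cannot be used as a test form. Second, a lower bound on the eigenvalues requires a way of filling cycles of $Z$ at the scale $d^{-1/2}$ with good estimates, including near the points where $Z$ is almost singular.

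Here is an outline of the proof. One of its steps follows the Kac--Rice computation of Letendre \cite{Let}. He writes a global invariant of a random submanifold of any codimension as the integral of a local quantity, by the Chern--Gauss--Bonnet theorem. He then computes the mean of this integral by the Kac--Rice formula, using the universal law of the jets given by the Bergman kernel. For us, the Hodge--Riemann relations play a role similar to that of the Chern--Gauss--Bonnet theorem. They express both terms of the Rayleigh quotient on $P^{p,q}$ as integrals of wedge products, in which the Hodge star no longer appears. The Kac--Rice formula evaluates such integrals for forms that come from $X$, and this produces the factor $\frac{m-k}{n-k}$.

It remains to show that a form of degree $k<m$ on $Z$ with bounded energy does come from $X$, up to an exact form with a small primitive and a small error. Such errors do not affect wedge products, as in the compensated compactness of Murat and Tartar \cite{Mur}. We prove this statement by an induction on scales. At the first scale we localize Bott's proof \cite{Bott} of the Lefschetz theorem, under a uniform transversality assumption like Donaldson's \cite{Don}. To reach the next scale, we glue local primitives along a sphere that avoids the degenerate regions, by Weil's \v{C}ech--de Rham argument \cite{Weil}. We then cross the interior of this sphere, however singular it is, by the estimate of Donnelly--Fefferman \cite{DF} and Gromov \cite{Gro}. \v{C}ech arguments were used to bound eigenvalues by McGowan \cite{McG}, and the counting of trees in our induction is borrowed from percolation theory, see \cite{Rath}.

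Section~\ref{sec random} contains the probabilistic estimates, and section~\ref{sec kahler} contains the facts we need about the Hodge Laplacian. The quantitative Lefschetz theorem is established in section~\ref{sec lefschetz}. We prove the main theorems in section~\ref{sec proofs}, and we make them explicit for abelian varieties in section~\ref{sec special}.

\section{Random submanifolds}\label{sec random}

\subsection{General setting}

We normalize the curvature by $\omega=\frac i2\partial\db\varphi$, where $e^{-\varphi}$ is the squared norm of a local holomorphic frame of $\cL$. Thus $\omega/\pi$ represents $c_1(\cL)$. The degree $d$ is always assumed to be large. The letters $C$ and $c$ stand for positive constants that depend neither on $d$ nor on $s$. For a form $\alpha$, we write $\Norm{\alpha}$ for its $L^2$ norm, and we set
\[
\Norm{\alpha}_*=\Norm{\alpha}+\Norm{\dd\alpha}.
\]

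The class of $Z$ is dual to $c_r(\cE\otimes\cL^d)$, so that $\Vol(Z)\leq Cd^r$. By Lelong's monotonicity formula, for all $z\in Z$ and $0<t\leq c$,
\begin{equation}\label{lelong}
ct^{2m}\leq\Vol(Z\cap B(z,t))\leq Ct^{2m}\Vol(Z).
\end{equation}

Local questions are studied in the rescaled metric $g_d=d\,g$. The manifolds $(X,g_d)$ and the bundles $\cE\otimes\cL^d$ have uniformly bounded geometry.

\subsection{The covariance kernel}

In this subsection and the next one, distances and norms are those of $g_d$. We multiply $s$ by $(\pi/d)^{n/2}$, which does not change $Z$. Its covariance kernel $E_d(x,y)$ is then $(\pi/d)^n$ times the Bergman kernel. Equivalently, its covariance operator is $\pi^n$ times an orthogonal projection of $L^2(X,g_d)$. We denote by $\nabla$ the Chern connection, so that $\nabla s(x)$ is complex linear.

\begin{prop}[{\cite[thm.~4.2.1]{MM1}, \cite[thm.~1]{MM2}}]\label{bergman}
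The following hold uniformly in $x,y\in X$.
\begin{enumerate}
\item The covariance of the complex Gaussian vector $(s(x),\nabla s(x))$ is $\Id+O(d^{-1/2})$.
\item For all $a$ and $b$, we have $|\nabla_x^a\nabla_y^bE_d(x,y)|\leq C_{a,b}\,e^{-c\dist(x,y)}$.
\end{enumerate}
\end{prop}

\subsection{Regular points}

For a linear map $u:\C^n\to\C^r$, we set $\sigma(u)=\min_{|v|=1}|u^*v|$. Let $\rho_0$ be a large constant, to be fixed in section~\ref{sec lefschetz}.

\begin{dfn}\label{regular}
A point $x\in X$ is \emph{regular} if both of the following conditions hold:
\begin{align}
|s|+|\nabla s|+|\nabla^2s|&\leq\rho_0&&\text{on }B(x,10^{m+1}\rho_0+1),\label{R1}\\
|s|+\sigma(\nabla s)&\geq\rho_0^{-2n-1}&&\text{on }B(x,10^{m+1}\rho_0).\label{R2}
\end{align}
\end{dfn}

\begin{lem}\label{peierls}
Let $\delta>0$. If $\rho_0$ is large enough, then the following holds for $d$ large. For every $q\geq1$, any $q$ given points at mutual distance at least $10^{m+2}\rho_0$ are all irregular with probability at most $\delta^q$.
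\end{lem}

\begin{proof}
The constants in this proof do not depend on $\rho_0$. Fix $h$ of the points, and let $B_1,\dots,B_h$ be their balls in \eqref{R1}.

Suppose first that these $h$ points all violate \eqref{R1}. Fix a maximal $\frac12$-separated subset of $X$. By elliptic estimates, it contains points $y_i$ within $\frac12$ of $B_i$ such that $\int_{B(y_i,1)}|s|^2\geq c\rho_0^2$. There are at most $(C\rho_0^{2n})^h$ choices for these points. For each choice, let $U$ be the union of the disjoint balls $B(y_i,1)$. The Gaussian quadratic form $\int_U|s|^2$ has trace at most $Ch$ and eigenvalues at most $\pi^n$. Hence $\E[\exp(c\int_U|s|^2)]\leq e^{Ch}$, and our event has probability at most $(C\rho_0^{2n}e^{-c\rho_0^2})^h$.

Suppose now that the $h$ points satisfy \eqref{R1} and violate \eqref{R2}. We set $\tau=|s|+\sigma(\nabla s)$ and $\eta=\rho_0^{-2n-1}$. The function $\tau$ is $C\rho_0$-Lipschitz on each $B_i$, so that
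\begin{equation}\label{volume bad}
\prod_{i=1}^h\Vol\{y\in B_i\mid\tau(y)<2\eta\}\geq(c\eta/\rho_0)^{2nh}.
\end{equation}
Take any points $y_i\in B_i$. They are $\rho_0$-separated. By Proposition~\ref{bergman} and the Schur test, the joint covariance of the $1$-jets of $s$ at these points lies between $\frac12\Id$ and $2\Id$. Their joint density is thus at most $C^h$ times that of independent jets with covariance $2\Id$.

If $\sigma(u)<2\eta$, then some row of $u$ lies within $C\eta$ of the span of the other rows. This span has complex codimension at least $m+1$. Consequently,
\[
\mathbb P\left[\tau(y_i)<2\eta\text{ for all }i\right]\leq(C\eta^{2r}\eta^{2m+2})^h=(C\eta^{2n+2})^h.
\]
The left-hand side of \eqref{volume bad} therefore has mean at most $(C\rho_0^{2n}\eta^{2n+2})^h$. By Markov's inequality, the second event has probability at most $(C\rho_0^{4n}\eta^2)^h=(C\rho_0^{-2})^h$.

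If all $q$ points are irregular, one of these two events occurs for some subset of size $h=\lceil q/2\rceil$. There are at most $2^q$ subsets, and the lemma follows.
\end{proof}

\subsection{The Kac--Rice formula}

We return to the metric $g$. For a $2m$-form $W$ on $Z$, or on $X$, we set
\[
I_Z(W)=\Big(\frac\pi d\Big)^r\int_ZW.
\]

\begin{prop}\label{equi}
There exists $\ell\geq1$, depending only on $n$, such that the following holds with probability $1-O(d^{-5/4})$. For every smooth $2m$-form $W$ on $X$,
\[
\Big|I_Z(W)-\int_XW\wedge\omega^r\Big|\leq Cd^{-1/4}\Norm{W}_{\mathcal C^\ell}.
\]
\end{prop}

\begin{proof}
Let $W(T)$ denote the value of $W$ on a positive orthonormal basis of the complex $m$-plane $T$. Then $\int_ZW$ is the integral over $Z$ of the function $W(\ker\nabla s)$. Let $p_x$ be the density of $s(x)$, and let $u=\nabla s(x)$, measured with $g_d$. The real Jacobian of $u$ is $\det(uu^*)$, so the Kac--Rice formula \cite[thm.~5.3]{Let} gives
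\[
\E[I_Z(W)]=\int_X\pi^rp_x(0)\;\E\left[W(\ker u)\det(uu^*)\mid s(x)=0\right]\dd V_X.
\]
By Proposition~\ref{bergman}, comparing Gaussian densities, we can replace $(s(x),u)$ by a standard Gaussian vector at the cost of $O(d^{-1/2})\Norm{W}_\infty$.

In that case $\pi^rp_x(0)=1$ and $\E[\det(uu^*)]=n!/m!$. Moreover, $\ker u$ is uniformly distributed and independent of $uu^*$. The mean of $W(\ker u)$ is a $U(n)$-invariant linear function of $W_x$, hence a multiple of $W\wedge\omega^r/\dd V_X$. Testing on $W=\omega^m$ shows that the multiple is $m!/n!$. Thus,
\begin{equation}\label{mean}
\E[I_Z(W)]=\int_XW\wedge\omega^r+O(d^{-1/2})\Norm{W}_\infty.
\end{equation}

Next, we write $|I_Z(W)|^2$ as an integral over $Z\times Z$, and we set $t=d^{-1/2}(\log d)^2$. By \eqref{lelong}, pairs of points at distance at most $t$ contribute at most $Ct^{2m}\Norm{W}_\infty^2$. For the other pairs, we apply the Kac--Rice formula to $(s(x),s(y))$ on $X\times X$. The covariance between the two jets is smaller than any power of $d^{-1}$. The integrand is therefore the product of the one-point integrands, up to an error of the same kind. This product has integral $O(t^{2n})\Norm{W}^2_\infty$ over the close pairs. Since $m\geq2$, we obtain:
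\[
\E\left[|I_Z(W)-\E I_Z(W)|^2\right]\leq Cd^{-7/4}\Norm{W}_\infty^2.
\]

Let $(W_i)$ be an orthonormal basis of eigenforms of degree $2m$ on $X$, with eigenvalues $\mu_i$. By Weyl's law and the Sobolev inequality, we can choose $\ell$ such that $\sum_i(1+\mu_i)^{-\ell}\Norm{W_i}_\infty^2<\infty$. The squared $H^{-\ell}$ norm of the current $I_Z-\E I_Z$ then has mean $O(d^{-7/4})$. We conclude by Markov's inequality and \eqref{mean}.
\end{proof}

\section{The Hodge Laplacian of a K\"ahler manifold}\label{sec kahler}

This section is deterministic. In the first two subsections, $M$ is a compact K\"ahler manifold of dimension $N$.

\subsection{Structure of the eigenspaces}

The first part of the next lemma is known, see Jakobson, Strohmaier and Zelditch \cite{JSZ}. We give the proof because we need the bounds in the second part.

\begin{lem}\label{structure}
\begin{enumerate}
\item Each positive eigenvalue on $P^{p,q}(M)$, with $p+q<N$, contributes one copy of itself to the spectrum in bidegree $(p+l+e,\,q+l+e')$, for each $l\in\{0,\dots,N-1-p-q\}$ and each $e,e'\in\{0,1\}$. The whole positive spectrum of $\Delta$ is obtained in this way.
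\item Let $\lambda_*$ be the smallest positive eigenvalue of $\Delta$. Let $\eta\in\Omega^{p,q}(M)$, with $p+q<N$, and let $\alpha$ be its orthogonal projection on $P^{p,q}(M)$. Then
\[
\eta=\alpha+\omega\wedge\zeta_0+\partial\zeta_1+\db\zeta_2,\qquad
\Norm{\alpha}_*+\sum_i\Norm{\zeta_i}_*\leq C_N(1+\lambda_*^{-1/2})\Norm{\eta}_*.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Consider the eigenspace associated with $\lambda>0$. On it, the operators $a=\sqrt{2/\lambda}\,\partial$ and $b=\sqrt{2/\lambda}\,\db$ satisfy the canonical anticommutation relations. The eigenspace is thus the orthogonal sum of the isometric copies $\cV$, $a\cV$, $b\cV$ and $ab\cV$ of $\cV=\ker a^*\cap\ker b^*$.

The K\"ahler identities read $[\Lambda,a]=ib^*$ and $[\Lambda,b]=-ia^*$. They show that $L'=L+iab$ and its adjoint $\Lambda'$ commute with $a$, $b$, $a^*$ and $b^*$. On $\cV$, we have $\Lambda'=\Lambda$, and $[\Lambda',L']=N-1-k$ in degree $k$. So $\cV$ is a representation of $\mathfrak{sl}_2$ whose primitive vectors are the $\lambda$-eigenforms in the spaces $P^{p,q}(M)$. Its Lefschetz decomposition proves the first part.

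For the second part, let $\eta_\lambda$ be the component of $\eta$ in this eigenspace. We write
\[
\eta_\lambda=v+av_1+bv_2+abv_3\qquad\text{and}\qquad v=\alpha_\lambda+L'\zeta_{0,\lambda},
\]
where $v$, the $v_i$ and $\zeta_{0,\lambda}$ lie in $\cV$, and $\Norm{\zeta_{0,\lambda}}\leq C_N\Norm{v}$. This is a decomposition of the required shape, with $\Norm{\zeta_{i,\lambda}}\leq C_N\lambda^{-1/2}\Norm{\eta_\lambda}$ for $i=1,2$.

Every $\lambda$-eigenform $\zeta$ satisfies $\Norm{\dd\zeta}\leq\sqrt\lambda\Norm{\zeta}$. Besides, $v$ is coclosed, so $\lambda\Norm{v}^2=\langle\dd v,\dd\eta_\lambda\rangle$ and $\sqrt\lambda\Norm{v}\leq\Norm{\dd\eta_\lambda}$. This gives the bound for $\eta_\lambda$. For $\lambda=0$, we use the Lefschetz decomposition of harmonic forms. Summing over $\lambda$ ends the proof.
\end{proof}

\subsection{The Hodge--Riemann relations}

\begin{lem}\label{HR}
Let $k=p+q<N$. A form $\alpha\in\Omega^{p,q}(M)$ belongs to $P^{p,q}(M)$ if and only if
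\begin{equation}\label{wedge primitive}
\alpha\wedge\omega^{N-k+1}=0\qquad\text{and}\qquad\dd\alpha\wedge\omega^{N-k}=0.
\end{equation}
In this case, for every $\beta\in\Omega^{p,q}(M)$,
\begin{align}
(N-k)!\,\langle\alpha,\beta\rangle&=\epsilon_0\int_M\alpha\wedge\bar\beta\wedge\omega^{N-k},\label{HR0}\\
(N-k)!\,\langle\Delta\alpha,\beta\rangle&=(N-k)\,\epsilon_1\int_M\alpha\wedge\partial\db\bar\beta\wedge\omega^{N-k-1},\label{HR1}
\end{align}
where the non-zero constants $\epsilon_0$ and $\epsilon_1$ depend on $(p,q)$ but not on $N$.
\end{lem}

\begin{proof}
Condition \eqref{wedge primitive} says that $\alpha$ and $\dd\alpha$ are primitive. If $\Lambda\alpha=0$, then $\Lambda\dd\alpha=i\db^*\alpha-i\partial^*\alpha$. This vanishes exactly when $\dd^*\alpha$ does, because $\alpha$ has pure type. Equation \eqref{HR0} is Weil's formula for the Hodge star of a primitive form. Finally, $\langle\Delta\alpha,\beta\rangle=2\langle\partial\alpha,\partial\beta\rangle$. We apply Weil's formula to the primitive form $\partial\alpha$ and integrate by parts, which gives \eqref{HR1}.
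\end{proof}

\subsection{Forms with small support}

The following estimate holds for every smooth $Z$, with no quantitative transversality.

\begin{lem}\label{gromov}
Use the metric $g_d$, and let $1\leq R\leq c\sqrt d$. Let $\alpha$ be a form of degree $k<m$ with compact support in $Z\cap B(x,3R)$. On this set, we can write $\alpha=\dd\beta+\gamma$ with $\Norm{\beta}\leq CR\Norm{\alpha}$ and $\Norm{\gamma}\leq CR\Norm{\dd\alpha}$. If $k=0$, then $\beta=0$.
\end{lem}

\begin{proof}
We use Gromov's theorem \cite[thm.~1.4.A]{Gro}. It states that, on a complete K\"ahler manifold of dimension $m$ whose K\"ahler form is $\dd\theta$ with $\theta$ bounded, we have $\Delta\geq c_m\Norm{\theta}_\infty^{-2}$ on $L^2$ forms of degree $k\neq m$.

Choose holomorphic coordinates centered at $x$ in which $g_d$ is nearly Euclidean. Equip the coordinate ball of radius $10R$ with its complex hyperbolic metric. The intersection of $Z$ with this ball satisfies Gromov's hypotheses, with a universal bound on $\theta$. For this metric, we set $\beta=\dd^*\Delta^{-1}\alpha$ and $\gamma=\dd^*\dd\Delta^{-1}\alpha$. Then $\Norm{\beta}\leq C\Norm{\alpha}$. Since $\dd\gamma=\dd\alpha$ and $\dd^*\gamma=0$, we also have $\Norm{\gamma}\leq C\Norm{\dd\alpha}$. On $B(x,3R)$, the hyperbolic metric is uniformly equivalent to $R^{-2}g_d$, and the result follows.
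\end{proof}

\section{A quantitative Lefschetz theorem}\label{sec lefschetz}

Until section~\ref{sub global}, distances, volumes and norms are those of $g_d$. All radii will be bounded by a power of $\log d$.

\subsection{Good balls}

\begin{dfn}
Let $Q\geq1$. The ball $B(x,R)$ is \emph{$Q$-good} if the following conditions hold.
\begin{enumerate}
\item The set $Z$ meets $B(x,3R)$, and $\Vol(Z\cap B(x,R))\leq Q$.
\item Let $\alpha$ be a form of degree $k<m$ on $Z\cap B(x,4R)$. On $Z\cap B(x,R)$, we can write $\alpha=\dd\beta+\gamma$, with
\[
\Norm{\beta}\leq Q\Norm{\alpha}_*\qquad\text{and}\qquad\Norm{\gamma}\leq Q\Norm{\dd\alpha}.
\]
If $k=0$, the term $\dd\beta$ is replaced by a constant. The norms of $\alpha$ and $\dd\alpha$ are taken on $Z\cap B(x,4R)$.
\end{enumerate}
\end{dfn}

We set $K=(m+1)^2$ and $\rho_j=(10^{m+3}K)^j\rho_0$. For each $j$, we fix a maximal $\rho_j$-separated subset of $X$, and we call its points the \emph{sites of level $j$}. Such a site $x$ is said to be $Q$-good if the balls $B(x,10^l\rho_j)$ are $Q$-good for all $l\in\{0,\dots,m\}$.

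\subsection{The first scale}

\begin{lem}\label{base}
For every large enough $\rho_0$, there exists $Q_0$ such that, for $d$ large, every regular site of level $0$ is $Q_0$-good.
\end{lem}

\begin{proof}
Assume the contrary. There are then a radius $R=10^l\rho_0$, degrees $d_i\to\infty$, sections $s_i$ and points $x_i$ regular for $s_i$, such that $B(x_i,R)$ is not $i$-good.

In suitable holomorphic coordinates and frames centered at $x_i$, the metric $g_{d_i}$ converges to the Euclidean one, and the bundle metric converges to $e^{-|z|^2}\Id$. After extraction, $s_i$ converges smoothly on $B(0,5R)$ to a holomorphic map $f$ with values in $\C^r$. The corresponding section $s$ has norm $|s|=|f|e^{-|z|^2/2}$, and it satisfies $|s|\leq\rho_0$ and $|s|+\sigma(\nabla s)\geq\eta$, where $\eta=\rho_0^{-2n-1}$. In particular, $Y=f^{-1}(0)$ is smooth. We first prove the following claim.

\smallskip
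\emph{The set $Y$ meets $B(0,2R+2)$. For $k<m$, every reduced $k$-cycle in $Y\cap B(0,R+1)$ bounds in $Y\cap B(0,3R)$.}
\smallskip

Let $u=|s|e^{|z|^2/4}=|f|e^{-|z|^2/4}$. At a point outside $Y$, the vectors $v$ such that $\dd f(v)\in\C f$ form a complex subspace of dimension at least $m+1$. The Levi form of $\log|f|^2$ vanishes on this subspace, so that of $\log u$ is negative definite there. A real subspace on which the Hessian of $\log u$ is non-negative therefore meets its image by $i$ trivially within it. It follows that this Hessian has at least $m+1$ negative eigenvalues.

On $B(0,R+1)$, we have $u<e^{R^2/2}-1$. Consider the region where $2R\leq|z|\leq4R$ and $0<u\leq e^{R^2/2}$. There $|s|\leq e^{-R^2/2}$, hence the gradient of $|s|$ has norm at least $\sigma(\nabla s)\geq\eta/2$. This gives $|\nabla u|\geq e^{R^2}\eta/4$. The total length of a descending gradient line of $u$ inside this region is thus at most $4e^{-R^2/2}/\eta<1$. Consequently, descending lines that start in $B(0,R+1)$ never leave $B(0,2R+1)$.

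The critical points of $u$ in $\{|z|\leq4R,\ 0<u\leq e^{R^2/2}\}$ form a compact subset of $B(0,2R)\setminus Y$. We perturb $u$ slightly near this subset, so that they become non-degenerate, still with index at least $m+1$. The confinement of the descending lines is unaffected. The points of $B(0,R+1)$ that do not tend to $Y$ under the descending flow of $u^2$ then lie in a countable union of submanifolds of codimension at least $m+1$. Following any other point shows that $Y$ meets $B(0,2R+2)$.

A reduced $k$-cycle in $Y\cap B(0,R+1)$ bounds a smooth chain in $B(0,R+1)$, of dimension $k+1\leq m$. After a perturbation that fixes its boundary, this chain avoids the above submanifolds. By compactness, the flow carries it in finite time into an arbitrarily thin tubular neighborhood of $Y$, without moving its boundary. Projecting onto $Y$ proves the claim.

Now choose compact domains $Y'\subset Y''$ in $Y$, with smooth boundaries, such that
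\[
Y\cap B(0,R+\tfrac12)\subset Y'\subset B(0,R+1),\qquad Y\cap B(0,3R)\subset Y''\subset B(0,3R+1).
\]
The Hodge decomposition on $Y''$ with absolute boundary conditions writes any $k$-form as $\alpha=\dd\beta+h+\gamma$. Here $\Norm{\beta}+\Norm{h}\leq C\Norm{\alpha}$, $\Norm{\gamma}\leq C\Norm{\dd\alpha}$, and $h$ lies in a fixed finite-dimensional space of closed forms. By the claim, if $0<k<m$, then $h$ is exact on $Y'$, with a primitive of norm at most $C\Norm{h}$. If $k=0$, then $h$ is constant on $Y'$.

By transversality, there are embeddings of $Y''$ into $Z_{s_i}\cap B(x_i,4R)$ that converge smoothly to the inclusion. For $i$ large, the image of $Y'$ contains $Z_{s_i}\cap B(x_i,R)$. Transporting the decomposition shows that $B(x_i,R)$ is $C$-good, with $C$ independent of $i$. This is a contradiction.
\end{proof}

\subsection{Gluing local primitives}

Let $(x_i)$ be the sites of level $j$, and let $\rho=\rho_j$. For a form $W$ on an open set $S\subset X$, we set
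\[
[W]^2=\sum_i\ \sup_{S\cap B(x_i,\rho)}|W|^2.
\]

\begin{lem}\label{glue}
Assume that all the sites within $2\rho$ of $S$ are $Q$-good. Let $\alpha$ be a form of degree $k<m$ on the part of $Z$ within $10^{m+1}\rho$ of $S$. There exist a $k$-form $W$ on $S$ and forms $\beta$ and $\gamma$ on $Z\cap S$ such that $\alpha=W_{|Z}+\dd\beta+\gamma$ on $Z\cap S$, and
\[
[W]+\Norm{\beta}\leq CQ^m\Norm{\alpha}_*,\qquad[\dd W]+\Norm{\gamma}\leq CQ^m\Norm{\dd\alpha}.
\]
\end{lem}

\begin{proof}
Let $(\chi_i)$ be a partition of unity subordinate to the balls $B(x_i,2\rho)$, with $|\dd\chi_i|\leq C$. We consider the tuples $I=(i_0,\dots,i_l)$ whose balls have a common point in $S$. An \emph{$l$-cochain} is a family $\eta=(\eta_I)$ of forms, where $\eta_I$ is defined on the part of $Z$ in a ball centered at $x_{i_0}$. Its norm is the $\ell^2$ sum of the $L^2$ norms. We denote by $\delta$ the \v{C}ech differential. It is bounded, and it reduces the radius of definition by at most $4\rho$. We set
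\[
\Psi(\eta)=\sum_I\chi_{i_0}\,\dd\chi_{i_1}\wedge\dots\wedge\dd\chi_{i_l}\wedge\eta_I.
\]
Since $\sum\chi_i=1$ and $\sum\dd\chi_i=0$, we have on $Z\cap S$:
\begin{equation}\label{psi}
\dd\Psi(\eta)=\Psi(\delta\eta)+(-1)^l\Psi(\dd\eta).
\end{equation}

Let $R_l=10^{m-l}\rho$. For $0\leq l\leq k$, we construct an $l$-cochain $\eta^l$ of $(k-l)$-forms, defined on balls of radius $4R_l$, such that
\[
\delta\eta^l=0,\qquad\Norm{\eta^l}\leq CQ^l\Norm{\alpha}_*,\qquad\Norm{\dd\eta^l}\leq CQ^l\Norm{\dd\alpha}.
\]
We start with $\eta_i^0=\alpha$. The first bounds hold because the balls have bounded overlap.

Let $l<k$. Since the sites are good, we can write $\eta^l=\dd b^l+e^l$ on the balls of radius $R_l$, with $\Norm{b^l}\leq CQ^{l+1}\Norm{\alpha}_*$ and $\Norm{e^l}\leq CQ^{l+1}\Norm{\dd\alpha}$. We set $\eta^{l+1}=(-1)^{l+1}\delta b^l$, which makes sense because $4R_{l+1}\leq R_l-4\rho$. Then $\dd\eta^{l+1}=(-1)^l\delta e^l$, so the bounds propagate. Moreover, by \eqref{psi},
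\begin{equation}\label{telescope}
\Psi(\eta^l)=\Psi(\eta^{l+1})+(-1)^l\dd\Psi(b^l)+\Psi(e^l).
\end{equation}

At the last step, $\eta^k=a+e^k$, where $a$ is a cochain of constants and $\Norm{e^k}\leq CQ^{k+1}\Norm{\dd\alpha}$. Note that $\delta a=-\delta e^k$ on balls of radius $R_k-4\rho\geq6\rho$. Each of these balls contains a volume at least $c$ of $Z$, by \eqref{lelong} and because $Z$ meets $B(x_{i_0},3\rho)$. Hence,
\[
\Norm{a}_{\ell^2}\leq CQ^m\Norm{\alpha}_*\qquad\text{and}\qquad\Norm{\delta a}_{\ell^2}\leq CQ^m\Norm{\dd\alpha}.
\]
The form $W=\Psi(a)$ is defined on all of $S$, and $\dd W=\Psi(\delta a)$. Since $\Psi(\eta^0)=\alpha$, summing \eqref{telescope} over $l$ gives the result, with $\beta=\sum_{l<k}(-1)^l\Psi(b^l)$ and $\gamma=\sum_{l\leq k}\Psi(e^l)$.
\end{proof}

\subsection{From one scale to the next}

Regular sites of level $0$ are defined by Definition~\ref{regular}. We extend this notion by induction. A site $x$ of level $j+1$ is \emph{regular} if the following holds for each $R\in\{10^l\rho_{j+1}\mid0\leq l\leq m\}$. Among the $K$ spheres with center $x$ and radii $(1+\frac iK)R$, where $1\leq i\leq K$, there is one such that all the sites of level $j$ within $3\rho_j$ of it are regular.

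\begin{lem}\label{step}
If the regular sites of level $j$ are $Q_j$-good, then those of level $j+1$ are $Q_{j+1}$-good, where $Q_{j+1}=C\rho_{j+1}^2Q_j^{m+1}$ and $C$ does not depend on $j$.
\end{lem}

\begin{proof}
Let $x$ be a regular site of level $j+1$, and let $R$ be one of the above radii. Let $t$ be the radius of the sphere given by the definition, and let
\[
S=\{y\in X\mid|\dist(x,y)-t|<\rho_j\}.
\]
This shell is covered by a bounded number of balls of radius $\rho_j$ centered at good sites. Hence $\Vol(Z\cap S)\leq CQ_j$, and $Z$ meets $B(x,3R)$.

Let $\chi$ be a cutoff function equal to $1$ on $B(x,t-\rho_j/2)$, supported in $B(x,t+\rho_j/2)$, and such that $|\dd\chi|\leq C$. Note that $\chi=1$ on $B(x,R)$. Lemma~\ref{gromov} applied to $\chi$ gives $\Vol(Z\cap B(x,R))\leq CR^2Q_j$.

Let $\alpha$ be a $k$-form on $Z\cap B(x,4R)$, with $0<k<m$. Lemma~\ref{glue} writes it as $W_{|Z}+\dd\beta+\gamma$ on $Z\cap S$. In normal coordinates, $S$ is a round shell, and $0<k<2n-1$. We can thus write $W=\dd W'+W''$ on $S$, with
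\[
\Norm{W'}_\infty\leq CR\Norm{W}_\infty\qquad\text{and}\qquad\Norm{W''}_\infty\leq CR\Norm{\dd W}_\infty.
\]
Indeed, the radial homotopy formula reduces this to the sphere $\mathbb S^{2n-1}$. That sphere has no harmonic $k$-form, and its Hodge homotopy operator $\dd^*\Delta^{-1}$ is bounded on $L^\infty$. Restricting to $Z$, we obtain $\alpha=\dd\beta_1+\gamma_1$ on $Z\cap S$, with
\[
\Norm{\beta_1}\leq CRQ_j^{m+1}\Norm{\alpha}_*\qquad\text{and}\qquad\Norm{\gamma_1}\leq CRQ_j^{m+1}\Norm{\dd\alpha}.
\]

The form $\alpha'=\chi\alpha+\dd\chi\wedge\beta_1$ has compact support in $Z\cap B(x,3R)$, and it equals $\alpha$ on $Z\cap B(x,R)$. Its differential is
\[
\dd\alpha'=\chi\,\dd\alpha+\dd\chi\wedge\gamma_1.
\]
Applying Lemma~\ref{gromov} to $\alpha'$ gives the required decomposition.

If $k=0$, the same argument yields $\alpha=a+\gamma_1$ on $Z\cap S$, where $a$ is a constant. We then take $\alpha'=\chi(\alpha-a)$.
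\end{proof}

Let $J$ be the smallest integer such that $K^J\geq(n+2)\log d$. Then $\rho_J$ is bounded by a power of $\log d$. The recursion in Lemma~\ref{step} gives
\[
\log Q_J\leq C(m+1)^J=CK^{J/2}\leq C\sqrt{\log d}.
\]
Thus $\rho_J$ and $Q_J$ are both $d^{o(1)}$.

\begin{prop}\label{all good}
If $\rho_0$ is large enough, then with probability $1-O(d^{-2})$ all the sites of level $J$ are regular, and hence $Q_J$-good.
\end{prop}

\begin{proof}
Let $x$ be an irregular site of level $j+1$. For some $R$, each of the $K$ spheres passes within $3\rho_j$ of an irregular site of level $j$. We call these $K$ sites the children of $x$. They lie in $B(x,3\cdot10^m\rho_{j+1})$, and their mutual distances are at least $(10^{m+3}-6)\rho_j$.

Iterating, an irregular site of level $J$ is the root of a tree with $K^J$ irregular leaves of level $0$. The descendants of a site of level $j$ lie within $4\cdot10^m\rho_j$ of it. The leaves are therefore at mutual distance at least $10^{m+2}\rho_0$.

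Each child is chosen among at most $C_1$ sites, where $C_1$ depends neither on $j$ nor on $\rho_0$. So there are at most $C_1^{2K^J}$ possible trees with a given root. We fix $\rho_0$ so that Lemma~\ref{base} applies and Lemma~\ref{peierls} holds with $\delta=e^{-1}C_1^{-2}$. A given site of level $J$ is then irregular with probability at most $e^{-K^J}\leq d^{-n-2}$. There are $O(d^n)$ such sites.
\end{proof}

\subsection{Approximation by ambient forms}\label{sub global}

From now on we use the metric $g$, and $L^2$ norms on $Z$ are taken with respect to $(\pi/d)^r$ times the Riemannian measure. This measure has bounded total mass. We denote by $\mathcal G_d$ the event on which $s$ vanishes transversally and the conclusions of Propositions~\ref{equi} and~\ref{all good} hold. It has probability $1-O(d^{-5/4})$. All the estimates below are uniform on $\mathcal G_d$.

\begin{prop}\label{homotopy}
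Let $d^{-1/2}\leq t\leq1$. For every form $\alpha$ of degree $k<m$ on $Z$, there exists a $k$-form $A$ on $X$ such that:
\begin{enumerate}
\item $|I_Z((\alpha-A)\wedge\xi)|\leq t\,d^{o(1)}\Norm{\alpha}_*\Norm{\xi}_*$ for every $(2m-k)$-form $\xi$ on $Z$;
\item $\Norm{A}_*+\Norm{A_{|Z}}_*\leq d^{o(1)}\Norm{\alpha}_*$;
\item $\Norm{A}_{\mathcal C^\ell}\leq t^{-\ell-n}d^{o(1)}\Norm{\alpha}_*$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho=\rho_Jd^{-1/2}$, and let $B_i$ be the balls of radius $\rho$ centered at the sites $x_i$ of level $J$. For any form $W$ on $X$, we set $\mathcal N(W)^2=d^{-n}\sum_i\sup_{B_i}|W|^2$. By the volume bound for good sites,
\begin{equation}\label{trace}
\Norm{W}+\Norm{W_{|Z}}\leq d^{o(1)}\mathcal N(W).
\end{equation}
We apply Lemma~\ref{glue} at level $J$, with $S=X$. The pointwise norms of an $l$-form for $g_d$ and for $g$ differ by the factor $d^{-l/2}$. After rescaling, we thus obtain $\alpha=W_{|Z}+\dd\beta+\gamma$, with
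\[
\mathcal N(W)+\mathcal N(\dd W)\leq d^{o(1)}\Norm{\alpha}_*\qquad\text{and}\qquad\Norm{\beta}+\Norm{\gamma}\leq d^{-1/2+o(1)}\Norm{\alpha}_*.
\]

Let $A=e^{-t^2\Delta}W$ and $T=\int_0^{t^2}\dd^*e^{-\tau\Delta}\dd\tau$, so that $W=A+\dd TW+T\dd W$. For $\tau\leq1$, the kernels of $e^{-\tau\Delta}$ and $\sqrt\tau\,\dd^*e^{-\tau\Delta}$ on $X$ are bounded by $C\tau^{-n}\exp(-c\dist(x,y)^2/\tau)$. For $x\in B_i$, the integral of this bound over $y\in B_j$ is at most
\[
C(\rho/\rho')^{2n}e^{-\dist(x_i,x_j)/\rho'},\qquad\text{where }\rho'=\max(\rho,\sqrt\tau).
\]
This symmetric matrix has bounded row sums. By the Schur test, the operator norms of $e^{-t^2\Delta}$ and $T$ for $\mathcal N$ are at most $C$ and $Ct$ respectively.

Since $\dd A=e^{-t^2\Delta}\dd W$, the second point follows from \eqref{trace}. We also get $\alpha-A_{|Z}=\dd\beta'+\gamma'$ with $\Norm{\beta'}+\Norm{\gamma'}\leq t\,d^{o(1)}\Norm{\alpha}_*$, and Stokes' formula gives the first point. The third one is the usual smoothing estimate for the heat operator.
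\end{proof}

\section{Proofs of the main theorems}\label{sec proofs}

\subsection{The transfer operator}

With $\ell$ as in Proposition~\ref{equi}, we set
\[
\eps=\frac1{20(\ell+n)},\qquad\eps'=\frac{\eps}{8(\ell+n+1)},
\]
and from now on $c=\eps'/2$. Let $\cF$ be the sum of the eigenspaces of $\Delta$ on $X$, in all degrees, associated with eigenvalues at most $d^{2\eps'}$. Let $\Pi$ be the orthogonal projection onto $\cF$. This space is stable under $\partial$, $\db$, $L$, conjugation, the Hodge star and the decomposition into types. By elliptic estimates, every $V\in\cF$ satisfies
\begin{equation}\label{low}
\Norm{V}_{\mathcal C^\ell}+\Norm{V}_{H^2}\leq Cd^{\eps/8}\Norm{V}.
\end{equation}

Let $k<m$. On the space $\cF^k$ of $k$-forms in $\cF$, the pairing $\int_XV'\wedge V\wedge\omega^{n-k}$ is non-degenerate, uniformly in $d$. Indeed, up to conjugation it is the $L^2$ product twisted by $\pm*L^{n-k}$, which is pointwise invertible and commutes with $\Delta$. We can thus define a linear map $\cP:\Omega^k(Z)\to\cF^k$ by
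\begin{equation}\label{def P}
\forall V\in\cF^k,\qquad\int_X\cP\alpha\wedge V\wedge\omega^{n-k}=I_Z(\alpha\wedge V\wedge\omega^{m-k}).
\end{equation}

\begin{lem}\label{transfer}
The map $\cP$ sends $P^{p,q}(Z)$ to $P^{p,q}(X)$. Moreover, for all $\alpha,\alpha'\in\Omega^k(Z)$ and $V\in\cF^{2m-k}$,
\begin{align}
\Big|I_Z(\alpha\wedge V)-\int_X\cP\alpha\wedge V\wedge\omega^r\Big|&\leq Cd^{-\eps/2}\Norm{\alpha}_*\Norm{V},\label{T1}\\
\Big|I_Z(\alpha\wedge\alpha'\wedge\omega^{m-k})-\int_X\cP\alpha\wedge\cP\alpha'\wedge\omega^{n-k}\Big|&\leq Cd^{-c}\Norm{\alpha}_*\Norm{\alpha'}_*.\label{T2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{def P}, the map $\cP$ preserves types and commutes with conjugation. Let $\alpha\in P^{p,q}(Z)$. In \eqref{def P}, take $V=\omega\wedge V'$ or $V=\dd V'$, with $V'\in\cF$. The right-hand side vanishes by \eqref{wedge primitive}. The forms $\cP\alpha\wedge\omega^{n-k+1}$ and $\dd\cP\alpha\wedge\omega^{n-k}$ belong to $\cF$ and pair trivially with $\cF$, so they vanish. Thus $\cP\alpha\in P^{p,q}(X)$.

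For the estimates, we may assume that $\Norm{\alpha}_*=\Norm{\alpha'}_*=1$. Let $A$ and $A'$ be given by Proposition~\ref{homotopy} with $t=d^{-\eps}$. Their $\mathcal C^\ell$ norms are at most $d^{1/20+o(1)}$. Using Proposition~\ref{homotopy}, then Proposition~\ref{equi}, together with \eqref{low}, we get:
\[
I_Z(\alpha\wedge V)=\int_XA\wedge V\wedge\omega^r+O(d^{-\eps/2})\Norm{V}.
\]
We can replace $A$ by $\Pi A$ in this integral, since $V\wedge\omega^r\in\cF$. Comparing with \eqref{def P} shows that
\begin{equation}\label{PA}
\Norm{\cP\alpha-\Pi A}\leq Cd^{-\eps/2},
\end{equation}
and \eqref{T1} follows.

Next, we use the first point of Proposition~\ref{homotopy} twice, once with $\xi=\alpha'\wedge\omega^{m-k}$ and once with $\xi=A_{|Z}\wedge\omega^{m-k}$. Together with Proposition~\ref{equi}, this gives
\[
I_Z(\alpha\wedge\alpha'\wedge\omega^{m-k})=\int_XA\wedge A'\wedge\omega^{n-k}+O(d^{-\eps/2}).
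\]
By the Hodge decomposition on $X$, we have $A'-\Pi A'=\dd B+\Gamma$, where $\Norm{B}\leq d^{-\eps'}\Norm{A'}$ and $\Norm{\Gamma}\leq d^{-\eps'}\Norm{\dd A'}$. By Stokes' formula, replacing $A'$ by $\Pi A'$ changes the last integral by at most $d^{-\eps'+o(1)}$. After that, replacing $A$ by $\Pi A$ does not change it. Now \eqref{T2} follows from \eqref{PA} and from the bound $\Norm{A}+\Norm{A'}\leq d^{o(1)}$.
\end{proof}

We fix $(p,q)$ with $k=p+q<m$, and we set $\kappa=\frac{m-k}{n-k}$. We denote by $(\cdot,\cdot)_X$ the $L^2$ product on $X$ multiplied by $(n-k)!$, and by $(\cdot,\cdot)_Z$ the normalized $L^2$ product on $Z$ multiplied by $(m-k)!$.

\begin{lem}\label{intertwine}
For all $\alpha,\alpha'\in P^{p,q}(Z)$ and all $V\in\cF$ of type $(p,q)$, we have:
\begin{align}
(\alpha,V_{|Z})_Z&=(\cP\alpha,V)_X,\label{I1}\\
(\alpha,\alpha')_Z&=(\cP\alpha,\cP\alpha')_X+O(d^{-c})\Norm{\alpha}_*\Norm{\alpha'}_*,\label{I2}\\
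(\Delta\alpha,V_{|Z})_Z&=\kappa\,(\Delta\cP\alpha,V)_X+O(d^{-c})\Norm{\alpha}_*\Norm{V}.\label{I3}
\end{align}
\end{lem}

\begin{proof}
We apply Lemma~\ref{HR} to $\alpha$ on $Z$ and to $\cP\alpha$ on $X$. The first two identities follow from \eqref{HR0}, combined with \eqref{def P} and \eqref{T2}. For the third one, we use \eqref{HR1} on both manifolds, and \eqref{T1} with the test form $\partial\db\bar V\wedge\omega^{m-k-1}$. By \eqref{low}, this form has norm at most $Cd^{\eps/8}\Norm{V}$. The factor $\kappa$ is the ratio of the two values of $N-k$ in \eqref{HR1}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We begin with the lower bound:
\begin{equation}\label{lower}
\lambda_j^{p,q}(Z)\geq\kappa\,\lambda_j^{p,q}(X)-O(d^{-c}).
\end{equation}
We may assume that $\lambda_j^{p,q}(Z)\leq\kappa\lambda_j^{p,q}(X)$. Let $\alpha$ be a unit vector in the span of the first $j$ eigenforms in $P^{p,q}(Z)$. Then $\Norm{\alpha}_*$ and $\Norm{\Delta\alpha}_*$ are bounded. By \eqref{I2}, we have $(\cP\alpha,\cP\alpha)_X=(\alpha,\alpha)_Z+O(d^{-c})$, so that $\cP$ is injective on this span. Using \eqref{I3}, \eqref{I1} and \eqref{I2} in turn, we get:
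\[
\kappa\,(\Delta\cP\alpha,\cP\alpha)_X=(\cP\Delta\alpha,\cP\alpha)_X+O(d^{-c})=(\Delta\alpha,\alpha)_Z+O(d^{-c}).
\]
The min-max principle on $P^{p,q}(X)$ gives \eqref{lower}.

For $d$ large, $\cE\otimes\cL^d$ is ample. By the Lefschetz theorem for ample vector bundles \cite[thm.~7.1.1]{Laz}, the restriction $H^k(X,\C)\to H^k(Z,\C)$ is then an isomorphism for $k<m$. Thus the kernels of $\Delta$ on $P^{p,q}(X)$ and $P^{p,q}(Z)$ have the same dimension, namely $h^{p,q}-h^{p-1,q-1}$. By \eqref{lower} and the first part of Lemma~\ref{structure}, all the positive eigenvalues of $\Delta$ on $Z$ are therefore bounded below by a positive constant independent of $d$.

We turn to the upper bound. Let $V$ be a unit vector in the span of the first $j$ eigenforms in $P^{p,q}(X)$. This span is contained in $\cF$ for $d$ large, and $\Norm{V_{|Z}}_*$ is bounded. Let $\alpha$ be the orthogonal projection of $V_{|Z}$ on $P^{p,q}(Z)$. By the second part of Lemma~\ref{structure} and the gap we have just obtained,
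\[
\alpha=V_{|Z}-\omega\wedge\zeta_0-\partial\zeta_1-\db\zeta_2,\qquad\Norm{\alpha}_*+\sum_i\Norm{\zeta_i}_*\leq C.
\]

Let $V'$ be a unit vector in $P^{p,q}(X)\cap\cF$. We substitute the above expression in
\[
(\cP\alpha,V')_X=\epsilon_0\,I_Z(\alpha\wedge\bar V'\wedge\omega^{m-k}).
\]
By Proposition~\ref{equi} and \eqref{low}, the term coming from $V_{|Z}$ equals $(V,V')_X+O(d^{-c})$. After integration by parts, the three other terms are constant multiples of
\[
I_Z(\zeta_0\wedge\bar V'\wedge\omega^{m-k+1}),\quad I_Z(\zeta_1\wedge\partial\bar V'\wedge\omega^{m-k})\quad\text{and}\quad I_Z(\zeta_2\wedge\db\bar V'\wedge\omega^{m-k}).
\]
We apply \eqref{T1} to each $\zeta_i$. Up to $O(d^{-c})$, these terms become integrals over $X$ containing a factor $\bar V'\wedge\omega^{n-k+1}$, $\partial\bar V'\wedge\omega^{n-k}$ or $\db\bar V'\wedge\omega^{n-k}$. These three forms vanish by \eqref{wedge primitive}. Since $\cP\alpha-V$ belongs to $P^{p,q}(X)\cap\cF$, we have proved that
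\[
\Norm{\cP\alpha-V}=O(d^{-c}).
\]

By \eqref{I2}, it follows that $(\alpha,\alpha)_Z=(V,V)_X+O(d^{-c})$. In particular, the linear map $V\mapsto\alpha$ is injective. Finally, $\Delta\alpha\in P^{p,q}(Z)$, so that \eqref{I3} yields
\[
(\Delta\alpha,\alpha)_Z=(\Delta\alpha,V_{|Z})_Z=\kappa\,(\cP\alpha,\Delta V)_X+O(d^{-c})=\kappa\,(\Delta V,V)_X+O(d^{-c}).
\]
The min-max principle on $P^{p,q}(Z)$ gives $\lambda_j^{p,q}(Z)\leq\kappa\lambda_j^{p,q}(X)+O(d^{-c})$. Together with \eqref{lower}, this proves Theorem~\ref{main}.\qed

\subsection{Proof of Theorem~\ref{gap}}

By Lemma~\ref{structure}, a positive eigenvalue on $P^{p,q}(Z)$ appears exactly in the degrees between $p+q$ and $2m-p-q$, and there are no other positive eigenvalues. We saw that the kernels of $\Delta$ on $P^{p,q}(X)$ and $P^{p,q}(Z)$ have the same dimension. Theorem~\ref{main} therefore applies to $\lambda_+^{p,q}$, which gives the first statement.

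If $\eta$ is exact, we set $\beta=\dd^*\Delta^{-1}\eta$. Then $\dd\beta=\eta$, and $\Norm{\beta}^2=\langle\Delta^{-1}\eta,\eta\rangle\leq C\Norm{\eta}^2$.\qed

\section{A special case: abelian varieties}\label{sec special}

Let $X=\C^n/\Gamma$ be an abelian variety, and assume that $\omega$ is invariant under translations. The eigenforms of $X$ are the forms $e^{2i\pi\langle\xi,x\rangle}\alpha_0$, where $\xi$ belongs to the dual lattice and $\alpha_0$ is constant. The associated eigenvalue is $4\pi^2|\xi|^2$. For $\xi\neq0$, such a form lies in $P^{p,q}(X)$ if and only if $\alpha_0$ is a primitive $(p,q)$-form on the complex hyperplane orthogonal to $\xi$.

The limit of the positive spectrum on $P^{p,q}(Z)$ thus consists of the numbers $\frac{m-p-q}{n-p-q}\,4\pi^2|\xi|^2$. Each $\xi\neq0$ contributes with multiplicity
\[
\binom{n-1}{p}\binom{n-1}{q}-\binom{n-1}{p-1}\binom{n-1}{q-1}.
\]
Let $\lambda$ be the spectral gap of $X$, which is the same in all degrees. For $k<m$, the gap of $Z$ on $k$-forms converges to $\frac{m-k}{n-k}\lambda$. The gap of the full Hodge Laplacian of $Z$ converges to $\frac{\lambda}{r+1}$. It is attained in the degrees $m-1$, $m$ and $m+1$, and it is strictly smaller than the gap on functions.

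\end{document}
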